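\documentclass{amsart}
\usepackage{amssymb}

\title[Thue--Mahler Equations and Elliptic Surfaces]{Thue--Mahler Equations over Function Fields and Elliptic Surfaces with Prescribed Singular Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\begin{abstract}
We prove that at most $s^{C}$ semistable elliptic surfaces over the complex projective line have their singular fibres exactly over a given set of $s$ points, where $C$ is an absolute constant. This follows from a polynomial bound for the number of solutions with given support of a weighted Thue--Mahler equation over a complex function field. The bound does not depend on the base curve, provided that $s$ is at least a constant multiple of its genus. It also applies to the solutions of large degree of the $S$-unit equation. The proof shows that each solution satisfies one of boundedly many differential equations of bounded order and degree.
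\end{abstract}
\maketitle

\section{Introduction}\label{Intro}

Let $a$ and $b$ be coprime positive integers, and give the variables $x$ and $y$ the degrees $a$ and $b$. Let $F(x,y)\in\C[x,y]$ be a squarefree polynomial which is homogeneous of degree $c$ for this grading, and assume that
$$
\kappa=c-a-b>0 .
$$
The two main examples are $xy(x-y)$, with $a=b=1$, and $x^3-27y^2$, with $a=2$ and $b=3$. Let $K$ be the function field of a smooth projective complex curve $B$ of genus $g$, and let $S$ be a set of $s$ points of $B$. We are interested in the Thue--Mahler equation
\begin{equation}\label{TM}
F(x,y)\ \text{has no zero outside } S,
\end{equation}
in coprime unknowns $x$ and $y$.

The precise meaning of (\ref{TM}) is as follows. Pairs $(x,y)$ and $(\gamma^ax,\gamma^by)$, with $x,y,\gamma\in K^{*}$, are called \emph{equivalent}. The class of a pair is determined by the function $f=x^b/y^a$. A pair is \emph{primitive} at a point $v\in B$ if $x$ and $y$ are regular at $v$ and do not both vanish there. A \emph{solution} is a class, with $f$ non-constant, which for every $v\in B$ contains a pair that is primitive at $v$. Using such a pair, we put
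$$
m_v(f)=\ord_vF(x,y),\qquad \Sigma(f)=\{v\in B:\ m_v(f)>0\},
$$
and we call $\Sigma(f)$ the \emph{support} of the solution. Then (\ref{TM}) says that $\Sigma(f)\subset S$.

How fast can the number of solutions grow with $s$? If $B=\PP^1$ and $F=xy(x-y)$, every M\"obius transformation which sends three points of $S$ to $0$, $1$, $\infty$ is a solution. So a bound polynomial in $s$ is the most that can be hoped for. We will prove such a bound for the solutions whose support fills a fixed proportion of $S$.

\begin{thm}\label{main}
For every positive integer $h$ there is a constant $C=C(F,h)$ with the following property. If $s\geq C(g+1)$, then there are at most $s^{C}$ solutions $f$ with
$$
\Sigma(f)\subset S\qquad\text{and}\qquad |\Sigma(f)|\geq s/h .
$$
If $g=0$, the same bound holds for every $s\geq2$.
\end{thm}

The case $h=1$ counts the solutions with a given support. The multiplicities $m_v(f)$ are not prescribed, and the height inequality of Section \ref{Hei} leaves exponentially many possibilities for them. Taking $F=x^3-27y^2$, we obtain a polynomial form of Shafarevich's finiteness theorem.

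\begin{thm}\label{ell}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}
\item[(i)] If $S\subset\PP^1$ and $s\geq2$, then up to isomorphism at most $s^{C}$ semistable elliptic curves over $\C(t)$ have bad reduction exactly at the points of $S$.
\item[(ii)] If $S\subset B$ and $s\geq C(g+1)$, then the semistable elliptic curves over $K$ with bad reduction exactly at the points of $S$ have at most $s^C$ distinct $j$-invariants, and they form at most $4^gs^C$ isomorphism classes.
\end{enumerate}
Moreover, the number of non-constant semistable elliptic curves over $\C(t)$ with good reduction outside $S$ is at most $\exp(o(s))$, uniformly in $S$.
\end{thm}

Taking $F=xy(x-y)$, we obtain the following.

\begin{thm}\label{unit}
For every positive integer $h$ there is a constant $C=C(h)$ such that, if $s\geq C(g+1)$, then the equation $u_1+u_2=1$ has at most $s^C$ solutions in $S$-units of $K$ with $\deg u_1\geq s/h$.

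There is also an absolute constant $C$ such that, for every squarefree $Q\in\C[t]$ of degree $n\geq1$, the equation $A_1+A_2=A_3$ has, up to scaling, at most $(n+1)^C$ solutions in coprime polynomials for which $A_1A_2A_3$ has the same set of roots as $Q$.
\end{thm}

We do not obtain a polynomial bound for the number of all solutions of (\ref{TM}), since our exponent grows with $h$, and we do not treat families of curves of higher genus. The exponent given by the proof is very large, and we have made no attempt to reduce it.

The heights of the solutions of unit and Thue equations over function fields were bounded by Mason \cite{Mas}. In 1986, Evertse \cite{Eve} proved that the $S$-unit equation has at most $2\cdot7^{2s}$ non-constant solutions. The bound $2^{8r+8}$ of Beukers and Schlickewei \cite{BS}, for solutions in a group of rank $r$, is also exponential. It is an open problem whether the number of solutions over a complex function field is bounded by a polynomial in $s$. We refer to Corvaja and Zannier \cite{CZ} and to Evertse and Gy\H{o}ry \cite{EG} for discussions of this counting problem. Theorem \ref{unit} settles it for solutions of degree comparable to $s$, when the genus is small compared with $s$.

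Parshin \cite{Par} and Arakelov \cite{Ara} proved that only finitely many non-isotrivial families of curves of given genus at least $2$ are smooth outside $S$. Caporaso \cite{Cap} showed that their number is bounded in terms of $s$ and the two genera, and Heier \cite{Hei} gave an explicit bound, which involves iterated exponentials. For the finiteness theorem in the case of semistable elliptic surfaces, see Sch\"utt and Shioda \cite{SS}. The bounds known to us in that case, even for a fixed conductor, are at least exponential in $s$. The corresponding problem over $\mathbb{Q}$, to count the elliptic curves of conductor $N$, was studied by Brumer and Silverman \cite{BrS}. Our $s$ plays the role of $\log N$.

In December 2026, proofs of Vojta's conjecture were announced over number fields \cite{OAI} and over function fields \cite{Pen}. We have not examined them, and nothing below depends on them. It is possible that, applied to fibre powers in the manner of Caporaso, Harris and Mazur \cite{CHM}, they lead to stronger bounds over a fixed base curve. Our argument is elementary, and its constants are independent of the base curve.

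We will construct differential equations by the method of jet differentials of Green and Griffiths \cite{GG}. The gain comes, as in their work, from the divergence of the harmonic series, and we follow Demailly \cite{Dem} in averaging over a simplex. The main new point is the local construction of Section \ref{LJ}. It turns the fact that the solutions share their support into a saving, whatever their multiplicities are. Counting points by differential equations and B\'ezout's theorem goes back to Buium \cite{Bui} and to Hrushovski and Pillay \cite{HP}. The use of a Wronskian to express a bound for the degree as a differential equation appears in Pereira's work on invariant curves \cite{Per} and, for rational solutions over function fields, in the recent preprint \cite{DA}.

\section{Equivalent Pairs and Heights}\label{Hei}

Since $F$ is squarefree and $\gcd(a,b)=1$, we have, up to a constant factor,
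\begin{equation}\label{fac}
F=x^{\epsilon_1}y^{\epsilon_2}\prod_{i=1}^{r}(x^b-\tau_iy^a),
\end{equation}
where $\epsilon_1,\epsilon_2\in\{0,1\}$ and the $\tau_i$ are distinct and non-zero. With the origin removed, the curve $F=0$ is smooth, and it is the union of at most $c$ orbits for the action $(x,y)\mapsto(\gamma^ax,\gamma^by)$ of $\C^{*}$. By Euler's identity $axF_x+byF_y=cF$, the derivatives $F_x$ and $F_y$ have no common zero other than the origin.

Let $x$ and $y$ be elements of a differential field over $\C$ with $F(x,y)\neq0$, and put
\begin{equation}\label{le}
\lambda=\frac{F(x,y)'}{F(x,y)},\qquad \eta=\frac{byx'-axy'}{cF(x,y)} .
\end{equation}
Euler's identity gives
\begin{equation}\label{sys}
x'=\frac{a}{c}\,x\lambda+F_y\,\eta,\qquad y'=\frac{b}{c}\,y\lambda-F_x\,\eta .
\end{equation}
Suppose that $x$ and $y$ are power series in $t$ which do not both vanish at $0$. Then $\lambda$ has at most a simple pole, and one of $F_x$, $F_y$ is a unit. So by (\ref{sys}), $\eta$ has at most a simple pole. Both $\lambda$ and $\eta$ are regular if $F(x,y)$ does not vanish at $0$.

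Now let $(x,y)$ represent a solution $f$, and consider the differential
$$
\omega=\frac{by\,dx-ax\,dy}{cF(x,y)}=\frac{xy}{cF(x,y)}\,\frac{df}{f}\neq0 .
$$
Passing to the pair $(\gamma^ax,\gamma^by)$ multiplies $\omega$ by $\gamma^{-\kappa}$. For a point $v$ with local parameter $t$, let $k_v$ be the integer for which $(t^{ak_v}x,t^{bk_v}y)$ is primitive at $v$. By the remarks above,
\begin{equation}\label{om}
\ord_v\omega\geq\kappa k_v-1\ \text{ for all } v,\qquad \ord_v\omega\geq\kappa k_v\ \text{ for } v\notin\Sigma(f).
\end{equation}

The first part of the next lemma is the inequality of Mason and Szpiro.

\begin{lemma}\label{height}
Every solution $f$ satisfies
$$
\sum_v m_v(f)\leq\frac{c}{\kappa}\bigl(2g-2+|\Sigma(f)|\bigr),
$$
and is represented by a pair which is primitive at all but at most $g+1$ points.
\end{lemma}

\begin{proof}
Put $d=\sum k_v$. Since $m_v(f)=\ord_vF(x,y)+ck_v$, we have $\sum m_v(f)=cd$. Summing (\ref{om}) gives $2g-2\geq\kappa d-|\Sigma(f)|$, and the inequality follows.

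By changing the representative we may replace $\sum k_v\,v$ by any linearly equivalent divisor. For a point $v_0$, the divisor $\sum k_v\,v+(g-d)v_0$ has degree $g$, so it is equivalent to an effective divisor. This proves the second assertion.
\end{proof}

We fix a non-constant $z\in K$ of degree at most $g+1$, and put $D=d/dz$. Let $r_v=\ord_v dz$, and let $Z$ be the set of points with $r_v\neq0$. The differential $dz$ has at most $g+1$ distinct poles, of total order at most $2g+2$. Therefore
\begin{equation}\label{dz}
\sum_v\max(r_v,0)\leq4g,\qquad |Z|\leq5g+1 .
\end{equation}

\section{Outline of the Proof of Theorem \ref{main}}\label{Out}

The proof has two independent parts.

\begin{prop}\label{ode}
There are constants $J$, $n$, $q$ and $C_1$, depending only on $F$ and $h$, with the following property. If $s\geq C_1(g+1)$, then there are non-zero polynomials $P_1,\ldots,P_J\in K[X_0,\ldots,X_n]$ of total degree at most $q$, such that every solution $f$ with $\Sigma(f)\subset S$ and $|\Sigma(f)|\geq s/h$ satisfies
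$$
P_i(f,Df,\ldots,D^nf)=0
$$
for some $i$.
\end{prop}

\begin{prop}\label{count}
Let $P\in K[X_0,\ldots,X_n]$ be a non-zero polynomial of total degree at most $q$. The number of solutions $f$ with $\Sigma(f)\subset S$ and $P(f,Df,\ldots,D^nf)=0$ is at most
$$
\bigl(C_2(s+g+1)\bigr)^{2^n},
$$
where $C_2$ depends only on $F$, $n$ and $q$.
\end{prop}

Together these give the first assertion of Theorem \ref{main}. The remaining case, in which $g=0$ and $s$ is bounded, is treated at the end of Section \ref{SDE}.

To prove Proposition \ref{ode}, we look for a polynomial in $x$, $y$ and the derivatives of $\lambda$ and $\eta$ whose value at a solution has more zeros than poles. The $j$-th derivatives of $\lambda$ and $\eta$ have poles of order $j+1$ on the support. In Section \ref{LJ} we remove these poles, at the points of multiplicity at most $R$, by a triangular change of variables. In Section \ref{AB} we use the vanishing of $F(x,y)$ on the support to gain a fixed amount at each point of $S$. Multiplicities larger than $R$ cause a loss. In Section \ref{LM} we show that for each solution this loss is small for one of boundedly many values of $R$. Proposition \ref{count} is proved in Section \ref{SDE}, and Theorems \ref{ell} and \ref{unit} are deduced in Section \ref{App}.

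\section{Logarithmic Jets}\label{LJ}

Let
$$
\mathcal{J}=\C[x,y,\lambda_0,\lambda_1,\ldots,\eta_0,\eta_1,\ldots]
$$
be a polynomial ring. We give $\mathcal{J}[t^{\pm1}]$ the derivation $d/dt$ defined by $t'=1$, $\lambda_j'=\lambda_{j+1}$, $\eta_j'=\eta_{j+1}$, and by (\ref{sys}) with $\lambda=\lambda_0$ and $\eta=\eta_0$. We call $j$ the \emph{index} of $\lambda_j$ and $\eta_j$. The \emph{degree} is extended by $\deg t=\deg\lambda_j=0$ and $\deg\eta_j=-\kappa$. It is preserved by the derivation. We put
$$
\mathcal{A}=\C[t^{\pm1},x,y,\lambda_0,\eta_0].
$$

\medskip
\textbf{Definition.} An \emph{arc} is a pair of power series $x(t),y(t)\in\C[[t]]$ which do not both vanish at $0$ and satisfy $F(x(t),y(t))\neq0$. Its \emph{multiplicity} is the order of $F(x(t),y(t))$.
\medskip

Through (\ref{le}), an arc defines a homomorphism of differential rings $\mathcal{J}[t^{\pm1}]\to\C((t))$, so we may speak of the order of an element on an arc. On every arc, the elements $t\lambda_0$, $t\eta_0$ and $F\eta_0$ are regular, and the value of $t\lambda_0$ at $0$ is the multiplicity.

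Given an integer $A\geq2$, we define the \emph{weight} of a monomial by giving $t$, $x$, $y$ the weight $0$, and giving $\lambda_j$, $\eta_j$ the weight $w_j$, where
$$
w_0=1,\qquad w_j=(2j-1)A\quad(j\geq1).
$$
Note that $w_j\geq j+1$. The weight of a polynomial is the largest weight of its monomials.

\begin{lemma}\label{local}
For every integer $R\geq1$ there are an integer $A\geq2$ and elements $\hat\lambda_j,\hat\eta_j\in\mathcal{J}[t^{\pm1}]$, for $j\geq1$, homogeneous of degrees $0$ and $-\kappa$, with the following properties.
\begin{enumerate}
\item[(i)] The differences $\hat\lambda_j-\lambda_j$ and $\hat\eta_j-\eta_j$ involve no variable of index $j$ or more, and have weight at most $w_j$.
\item[(ii)] The elements $\hat\lambda_j$ and $\hat\eta_j$ are regular on every arc of multiplicity at most $R$. On an arc of multiplicity $m>R$, they have poles of order at most $\min(m,j+1)$.
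\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j\geq1$, and call an element \emph{tame} if it has the property described in (ii). Sums of tame elements are tame. So is the product of a tame element and an element which is regular on all arcs.

For $0\leq i\leq R$, put
$$
E_i=\prod_{\substack{0\leq l\leq R\\ l\neq i}}\left(\frac{t\lambda_0-l}{i-l}\right)^{R+1},\qquad
\nabla_i=\frac{d}{dt}+\lambda_0-\frac{i}{t}.
$$
The element $E_i$ is regular on all arcs. On an arc of multiplicity $m\leq R$, it takes the value $1$ at $t=0$ if $m=i$, and it has order at least $R+1$ if $m\neq i$. On every arc we have
\begin{equation}\label{conj}
\nabla_i^{\,j}\varphi=\frac{t^i}{F}\left(\frac{F\varphi}{t^i}\right)^{(j)} .
\end{equation}

Each of the elements that we construct will be a finite sum
\begin{equation}\label{shape}
\sum\psi\,\nabla^j\varphi,
\end{equation}
where $\psi,\varphi\in\mathcal{A}$, the operator $\nabla$ is one of $d/dt,\nabla_0,\ldots,\nabla_R$, and the triples $(\psi,\varphi,\nabla)$ do not depend on $j$. Such a sum is equal to $p\lambda_j+p^{*}\eta_j$ plus terms involving only indices less than $j$, where
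$$
p=\sum\psi\,\frac{\partial\varphi}{\partial\lambda_0},\qquad p^{*}=\sum\psi\,\frac{\partial\varphi}{\partial\eta_0}.
$$
We call $(p,p^{*})$ its \emph{symbol}. We will find tame sums with symbols $(1,0)$ and $(0,1)$.

\smallskip
\emph{Construction of $\hat\lambda_j$.} Put $\varphi_i=E_i\cdot(\lambda_0-i/t)$. Then $F\varphi_i/t^i$ is regular on every arc. Indeed, let $m$ be the multiplicity. If $m=i$, then $\lambda_0-i/t$ is regular. If $m>i$, the order is at least $m-i-1$. If $m<i$, it is at least $(R+1)+m-i-1$.

By (\ref{conj}), the order of $\nabla_i^{\,j}\varphi_i$ is therefore at least $i-m$. It is also at least $-j-1$, because $\varphi_i$ has at most a simple pole and $\nabla_i$ lowers the order by at most one. Hence $E_i\nabla_i^{\,j}\varphi_i$ is tame.

The sum of these elements over $i$ has symbol $(p,0)$, where $p=\sum E_i\,\partial\varphi_i/\partial\lambda_0$. This is a polynomial in $t\lambda_0$ which takes the value $1$ at $0,1,\ldots,R$. So $(1-p)/t$ is regular on the arcs of multiplicity at most $R$, and has at most a simple pole on the others. Consequently
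$$
\hat\lambda_j=\sum_{i=0}^{R}E_i\nabla_i^{\,j}\varphi_i+\frac{1-p}{t}\,(t\lambda_0)^{(j)}
$$
is tame. It has degree $0$ and symbol $(1,0)$.

\smallskip
\emph{Construction of $\hat\eta_j$.} The elements $x'$ and $y'$ of $\mathcal{A}$ are regular on all arcs. So
$$
X=(x')^{(j)}-\frac{a}{c}\,x\hat\lambda_j,\qquad Y=\frac{b}{c}\,y\hat\lambda_j-(y')^{(j)}
$$
are tame, and by (\ref{sys}) their symbols are $(0,F_y)$ and $(0,F_x)$. Consider the set
$$
\Gamma=\{(x,y,\xi)\in\C^3:\ (x,y)\neq(0,0),\ \ ax+cF_y\xi=0,\ \ by-cF_x\xi=0\}.
$$
On $\Gamma$ we have $F=0$ and $\xi\neq0$, and $\xi$ is determined by $(x,y)$. Hence $\Gamma$ is a finite union of orbits for the action of $\C^{*}$ with exponents $(a,b,-\kappa)$. Each of these orbits is Zariski closed in $\C^3$, since it has a non-zero coordinate with positive exponent and one with negative exponent. As $F_x$ and $F_y$ have no common zero on $\Gamma$, the Nullstellensatz gives $U,V\in\C[x,y,\xi]$ with
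$$
UF_y+VF_x=1\quad\text{on }\Gamma .
$$
The ideal of $\Gamma$ is homogeneous when $\deg\xi=-\kappa$, so we may take $U$ and $V$ homogeneous of degrees $b-c$ and $a-c$.

For $1\leq i\leq R$, put $U_i=U(x,y,t\eta_0/i)$ and $V_i=V(x,y,t\eta_0/i)$. These are regular on all arcs. Multiplying (\ref{sys}) by $t$ and putting $t=0$, we see that on an arc of multiplicity $i$ the value of $(x,y,t\eta_0/i)$ at $0$ lies in $\Gamma$. So $U_iF_y+V_iF_x$ takes the value $1$ there.

Since $F\eta_0$ is regular on all arcs, and $\eta_0$ has at most a simple pole, the argument used for $\varphi_0$ shows that $E_0\nabla_0^{\,j}\eta_0$ is tame. Put
$$
p^{*}=E_0+\sum_{i=1}^{R}E_i\,(U_iF_y+V_iF_x).
$$
This element is regular on all arcs, and takes the value $1$ at $0$ on those of multiplicity at most $R$. Therefore
$$
\hat\eta_j=E_0\nabla_0^{\,j}\eta_0+\sum_{i=1}^{R}E_i\,(U_iX+V_iY)+\frac{1-p^{*}}{t}\,(t\eta_0)^{(j)}
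$$
is tame. It has degree $-\kappa$ and symbol $(0,1)$.

\smallskip
\emph{The weights.} For a monomial, let $\iota$ be the sum of the indices of its factors $\lambda_l$, $\eta_l$, and let $\nu$ be the number of these factors. Each operator $\nabla$ raises both $\iota$ and $\iota+\nu$ by at most one. So there is an integer $C_0\geq1$, independent of $j$, such that every monomial of $\hat\lambda_j$ and $\hat\eta_j$ satisfies
$$
\iota\leq j,\qquad \nu\leq C_0+j-\iota .
$$
Take $A=C_0+1$, and consider such a monomial in which all indices are less than $j$. If $\iota=j$, it has at least two factors of positive index, and its weight is at most $2Aj-2A+C_0\leq w_j$. If $\iota=j-k$ with $k\geq1$, its weight is at most
$$
2A(j-k)+C_0+k\leq2Aj-(2A-1)+C_0=w_j .
$$
This proves (i).
\end{proof}

\section{An Auxiliary Basis}\label{AB}

Fix $R$, and take $A$, $\hat\lambda_j$ and $\hat\eta_j$ from Lemma \ref{local}. Let $\Phi$ be the endomorphism of the $\mathcal{A}$-algebra $\mathcal{J}[t^{\pm1}]$ which sends $\lambda_j$ to $\hat\lambda_j$ and $\eta_j$ to $\hat\eta_j$, for $j\geq1$. For positive integers $N$ and $M$, let $\mathcal{V}\subset\mathcal{J}$ be the span of the monomials of degree $0$ and weight at most $M$ in which all indices are at most $N$. This space is finite dimensional.

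By Lemma \ref{local}, the map $\Phi$ sends $\mathcal{V}[t^{\pm1}]$ to itself. Order the monomials in the variables of positive index lexicographically, with $\eta_N>\lambda_N>\cdots>\eta_1>\lambda_1$, and treat the elements of $\mathcal{A}$ as coefficients. Then $\Phi$ changes each term only by smaller terms. Hence
\begin{equation}\label{det}
\det\bigl(\Phi\mid\mathcal{V}[t^{\pm1}]\bigr)=1 .
\end{equation}

Put
$$
\varepsilon=\frac{\kappa}{16h^2abc}.
$$
It is essential for Section \ref{LM} that $\varepsilon$ does not depend on $R$.

\begin{lemma}\label{basis}
There are positive integers $N$, $M$, $\theta$ and $R^{+}>R$, a basis $\mathfrak{B}$ of $\mathcal{V}$, and integers $e(\mu)$ for $\mu\in\mathfrak{B}$, all depending only on $F$, $h$ and $R$, such that
\begin{equation}\label{neg}
\sum_{\mu\in\mathfrak{B}}e(\mu)\leq-\frac{\theta}{2}\,\dim\mathcal{V},
\end{equation}
and such that each $t^{e(\mu)}\Phi(\mu)$ has order at least $\theta\chi(m)$ on every arc of multiplicity $m$, where
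$$
\chi(m)=\begin{cases}
-1&\text{if } m=0,\\
2h-1&\text{if } 1\leq m\leq R,\\
2h-1-32m/\varepsilon&\text{if } R<m\leq R^{+},\\
2h-1-m/(8c)&\text{if } m>R^{+}.
\end{cases}
$$
\end{lemma}

\begin{proof}
Put $\sigma=\sum_{j=1}^{N}1/(2j-1)$, so that $\sigma\geq\frac12\log N$. We fix $N$ so large that
\begin{equation}\label{N}
\frac{4A}{\sigma}+\frac{25A^2}{\sigma^2N}\leq\frac{\varepsilon}{8}.
\end{equation}
Put $\nu=2N+2$ and
$$
\Lambda=\frac{\sigma M}{A(\nu+1)},\qquad\theta=\lfloor\varepsilon\Lambda\rfloor .
$$
The integer $M$ will be large. In particular $\theta\geq\varepsilon\Lambda/2>0$.

An \emph{exponent vector} is a tuple of non-negative integers $(n_j,l_j)_{0\leq j\leq N}$ with $\sum w_j(n_j+l_j)\leq M$. We attach to it the numbers
$$
L=\sum_{j=0}^{N}l_j,\qquad T=\sum_{j=1}^{N}(n_j+l_j).
$$
Let $\mathcal{P}_i$ be the space of homogeneous polynomials of degree $i$ in $x$ and $y$. Then $\mathcal{V}$ is the direct sum, over all exponent vectors, of the spaces $\mathcal{P}_{\kappa L}\prod\lambda_j^{n_j}\eta_j^{l_j}$. We have $\dim\mathcal{P}_i=i/(ab)+O(1)$. An element of $\mathcal{P}_i$ is divisible by $F$ as soon as it vanishes at one point of each of the at most $c$ orbits found in Section \ref{Hei}. So $\mathcal{P}_{\kappa L}$ has a basis of elements $F^kG$, with $G\in\C[x,y]$, in which each $k\geq0$ occurs at most $c$ times. This gives a basis $\mathfrak{B}$ of $\mathcal{V}$ consisting of elements
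$$
\mu=F^kG\prod_{j=0}^{N}\lambda_j^{n_j}\eta_j^{l_j}.
$$
We define
$$
e(\mu)=-\theta+\max(2h\theta-k,0)+(n_0+l_0)+M\cdot\mathbf{1}_{T>16\Lambda}.
$$

\smallskip
\emph{The orders.} Take an arc of multiplicity $m$. The factor $t^{n_0+l_0}$ cancels the pole of $\lambda_0^{n_0}\eta_0^{l_0}$. The product $t^{-\theta+\max(2h\theta-k,0)}F^kG$ has order at least $-\theta$ if $m=0$, and at least $(2h-1)\theta$ if $m\geq1$. The product $\prod_{j\geq1}\hat\lambda_j^{n_j}\hat\eta_j^{l_j}$ is regular if $m\leq R$. Otherwise it has a pole of order at most $\min(mT,M)$, since $j+1\leq w_j$. If $T>16\Lambda$, this pole is cancelled by the factor $t^M$. So for $m>R$ we lose at most
$$
\min(16\Lambda m,M)\leq\min(32\theta m/\varepsilon,M).
$$
This gives the required orders, for any integer $R^{+}>\max(R,8cM/\theta)$.

\smallskip
\emph{The sum of the exponents.} As $M\to\infty$, the points with coordinates $w_jn_j/M$ and $w_jl_j/M$ become equidistributed in the simplex
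$$
\{(\zeta_1,\ldots,\zeta_\nu):\ \zeta_i\geq0,\ \textstyle\sum\zeta_i\leq1\}.
$$
Let $\E$ denote the mean over this simplex, on which we regard $n_j$, $l_j$, $L$ and $T$ as linear functions. Dirichlet's integral gives
\begin{equation}\label{mom}
\E\prod\zeta_i^{k_i}=\frac{\nu!\,\prod k_i!}{(\nu+\sum k_i)!}\leq\prod\frac{k_i!}{(\nu+1)^{k_i}} .
\end{equation}
In particular $\E\zeta_i=1/(\nu+1)$ and $\E(\zeta_i\zeta_{i'})\leq2\,\E\zeta_i\,\E\zeta_{i'}$. Therefore
\begin{equation}\label{m1}
\E L\geq\Lambda,\qquad \E\bigl((n_0+l_0)L\bigr)\leq\frac{4M}{\nu+1}\,\E L=\frac{4A}{\sigma}\,\Lambda\,\E L .
\end{equation}
By (\ref{mom}) we also have $\E\exp\bigl((\nu+1)\sum c_i\zeta_i\bigr)\leq\prod(1-c_i)^{-1}\leq\exp(2\sum c_i)$ whenever $0\leq c_i\leq\frac12$. Take $c_i=1/(4j-2)$ for the two coordinates of index $j\geq1$, and $c_i=0$ for those of index $0$. We get $\E\exp(\sigma T/2\Lambda)\leq e^{2\sigma}$. So the set where $T>16\Lambda$ has measure at most $e^{-6\sigma}\leq N^{-3}$. As $L\leq M$ and $\nu+1\leq5N$,
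\begin{equation}\label{m2}
\E\bigl(M\cdot\mathbf{1}_{T>16\Lambda}\cdot L\bigr)\leq\frac{M^2}{N^3}\leq\frac{25A^2}{\sigma^2N}\,\Lambda\,\E L .
\end{equation}

Each exponent vector contributes $\kappa L/(ab)+O(1)$ elements to $\mathfrak{B}$. By (\ref{N}), (\ref{m1}) and (\ref{m2}), the sum of the last two terms of $e(\mu)$ has average at most $(\frac18+o(1))\theta$ over $\mathfrak{B}$. For a given exponent vector, the terms $\max(2h\theta-k,0)$ add up to at most $c(2h\theta)^2$. So their average over $\mathfrak{B}$ is at most
$$
(1+o(1))\,\frac{4h^2abc\,\theta^2}{\kappa\Lambda}\leq\left(\frac14+o(1)\right)\theta .
$$
The average of $e(\mu)$ is thus at most $(-\frac58+o(1))\theta$, and (\ref{neg}) holds when $M$ is large.
\end{proof}

\section{Ranges of Multiplicities}\label{LM}

In this section we prove Proposition \ref{ode}. All constants, including those implied by the symbol $O$, depend only on $F$ and $h$. We assume that $s\geq C_1(g+1)$, with $C_1$ sufficiently large.

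Put $J=\lceil256c/\varepsilon\rceil$. Define $R_1=1$ and $R_{i+1}=R_i^{+}$ by means of Lemma \ref{basis}. Let $f$ be a solution with $\Sigma(f)\subset S$ and $|\Sigma(f)|\geq s/h$. By Lemma \ref{height},
\begin{equation}\label{mass}
\sum_vm_v(f)\leq2cs .
\end{equation}
Hence for at least one $R\in\{R_1,\ldots,R_J\}$ we have
\begin{equation}\label{gap}
\sum_{R<m_v(f)\leq R^{+}}m_v(f)\leq\frac{\varepsilon s}{128}.
\end{equation}
We fix one of these $J$ values of $R$, together with the data of Lemma \ref{basis}, and let $\mathfrak{X}$ be the set of the solutions above which satisfy (\ref{gap}). It is enough to find one differential equation of bounded order and degree for all $f\in\mathfrak{X}$. By (\ref{mass}) and (\ref{gap}), each $f\in\mathfrak{X}$ satisfies
\begin{equation}\label{gain}
\sum_{v\in S}\chi\bigl(m_v(f)\bigr)\geq-s+2h\,|\Sigma(f)|-\frac{s}{4}-\frac{s}{4}\geq\frac{s}{2}.
\end{equation}

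For $Q\in\mathcal{V}\otimes K$ and a pair $(x,y)$ representing a solution, we write $Q[x,y]\in K$ for the value of $Q$ at $\lambda_j=D^j\lambda$ and $\eta_j=D^j\eta$. Here $\lambda$ and $\eta$ are given by (\ref{le}) for the derivation $D$.

\begin{lemma}\label{van}
There is a non-zero $Q\in\mathcal{V}\otimes K$ such that $Q[x,y]=0$ for every pair $(x,y)$ which represents an element of $\mathfrak{X}$ and is primitive at all but at most $(N+3)(g+1)$ points.
\end{lemma}

\begin{proof}
Put $S_0=S\setminus Z$. At a point $v\in S_0$, the function $t=z-z(v)$ is a local parameter, and $d/dt=D$. With this value of $t$, let $\mathcal{E}_v\subset\mathcal{V}\otimes K$ be the module over the local ring $\mathcal{O}_v$ spanned by the elements $t^{e(\mu)}\Phi(\mu)$, for $\mu\in\mathfrak{B}$. For $v\notin S_0$, put $\mathcal{E}_v=\mathcal{V}\otimes\mathcal{O}_v$. These lattices define a vector bundle $\mathcal{E}$ on $B$ of rank $\dim\mathcal{V}$. By (\ref{det}), (\ref{neg}) and (\ref{dz}),
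$$
\deg\mathcal{E}=-|S_0|\sum_{\mu}e(\mu)\geq\frac{\theta}{2}\,|S_0|\dim\mathcal{V}>g\dim\mathcal{V}.
$$
By the Riemann--Roch theorem, $\mathcal{E}$ has a non-zero global section $Q$.

Let $(x,y)$ be as in the statement, and suppose that $Q[x,y]\neq0$. Let $Z^{*}$ be the union of $Z$ and the set of points at which $(x,y)$ is not primitive. Then $|Z^{*}|=O(g+1)$. At a point $v\notin Z^{*}$ the pair defines an arc of multiplicity $m_v(f)$ in the parameter $z-z(v)$. Hence
$$
\ord_vQ[x,y]\geq\begin{cases}\theta\chi(m_v(f))&\text{if } v\in S\setminus Z^{*},\\ 0&\text{if } v\notin S\cup Z^{*}.\end{cases}
$$

Now let $v\in Z^{*}$. The derivation $D$ lowers the order at $v$ by at most $1+r_v$. With $k_v$ as in Section \ref{Hei}, we have $\ord_vx\geq-ak_v$ and $\ord_vy\geq-bk_v$, and by (\ref{om}),
$$
\ord_vD^j\lambda\geq-(j+1)(1+r_v),\qquad\ord_vD^j\eta\geq\kappa k_v-(j+1)(1+r_v).
$$
In a monomial of degree $0$ the multiples of $k_v$ cancel. So the value of each monomial of $\mathcal{V}$ has order at least $-M(1+\max(r_v,0))$ at $v$. The coefficients of $Q$ with respect to the monomials have poles of order $O(1)$, because the elements $t^{e(\mu)}\Phi(\mu)$ depend only on $F$, $h$ and $R$. By (\ref{dz}), the points of $Z^{*}$ together contribute at least $-O(g+1)$ to the sum of the orders.

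Since $\chi\leq2h$, removing the points of $Z^{*}$ from the sum in (\ref{gain}) decreases it by at most $O(g+1)$. We conclude that
$$
0=\sum_{v\in B}\ord_vQ[x,y]\geq\frac{\theta s}{2}-O(g+1).
$$
This is impossible when $C_1$ is large.
\end{proof}

The equation $Q=0$ has two unknowns. We use the freedom in the choice of the representative to obtain an equation in $f$ alone.

Choose integers $\alpha$ and $\beta$ with $b\alpha-a\beta=1$. Let $G$ and $X$ be differential indeterminates over $K$, and put
$$
x=G^aX^{\alpha},\qquad y=G^bX^{\beta},\qquad\text{so that}\qquad X=x^b/y^a,\qquad G=y^{\alpha}/x^{\beta}.
$$
Define $\lambda$ and $\eta$ by (\ref{le}). By (\ref{sys}), the $2N+4$ elements $x$, $y$, $\lambda^{(j)}$, $\eta^{(j)}$, with $0\leq j\leq N$, generate over $K$ the same field as the $2N+4$ indeterminates $G^{(j)}$, $X^{(j)}$, with $0\leq j\leq N+1$. They are therefore algebraically independent, and $Q$ becomes a non-zero rational function of these indeterminates. After multiplication by bounded powers of $G$, $X$ and $F(X^{\alpha},X^{\beta})$, it becomes a non-zero polynomial
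$$
\widetilde{Q}\bigl(G,\ldots,G^{(N+1)};X,\ldots,X^{(N+1)}\bigr)
$$
over $K$, of bounded total degree.

Let $f\in\mathfrak{X}$. The pair given by Lemma \ref{height} corresponds to $X=f$ and $G=\gamma$, for some $\gamma\in K^{*}$. If $p\in\C[z]$ is non-zero and has degree at most $N+1$, then $p$ has at most $(N+2)(g+1)$ distinct zeros and poles on $B$. So Lemma \ref{van} applies to the pair with $G=\gamma p$, and
$$
\widetilde{Q}\bigl(\gamma p,\ldots,D^{N+1}(\gamma p);f,\ldots,D^{N+1}f\bigr)=0 .
$$
The left side is a polynomial over $K$ in the $N+2$ coefficients of $p$. It vanishes for all non-zero complex values of the coefficient vector, so it vanishes identically. The Wronskian of $\gamma,\gamma z,\ldots,\gamma z^{N+1}$ is not zero, so the first $N+2$ arguments are independent linear forms over $K$ in these coefficients.

It follows that, when $\widetilde{Q}$ is written as a polynomial in $G,\ldots,G^{(N+1)}$, each of its coefficients vanishes at $(f,\ldots,D^{N+1}f)$. Any non-zero coefficient is thus a differential equation of bounded order and degree satisfied by every $f\in\mathfrak{X}$. This proves Proposition \ref{ode}.

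\section{Solutions of One Differential Equation}\label{SDE}

We now prove Proposition \ref{count}. We first express the condition $\Sigma(f)\subset S$ by differential equations, whose order grows linearly with $s+g$.

Put $k=ab$, $G_0=y^{a\kappa}$ and $G_1=x^by^{a(\kappa-1)}$. For $i=0,1$, the expression $G_i\,\omega^k$ does not change when $(x,y)$ is replaced by an equivalent pair. By (\ref{fac}),
$$
G_i\,\omega^k=\rho_i(f)\,(df)^k,\qquad\text{where}\qquad\rho_i(u)=\text{const}\cdot\frac{u^{j_i}}{u^k\prod_{l=1}^{r}(u-\tau_l)^k}
$$
and $0\leq j_i\leq rk$. So $\rho_1(u)=u\rho_0(u)$, and the differentials $\rho_i(u)(du)^k$ have poles of order at most $k$ at all points of $\PP^1$, including $\infty$.

Let $\mathcal{U}$ be the space of $\varphi\in K$ for which $\varphi\,(dz)^k$ is regular outside $S$ and has poles of order at most $k$ on $S$. Its dimension $n_0$ is at most $k(2g+s)+1$. Computing $G_i\,\omega^k$ with a primitive pair at each point, we see from (\ref{om}) that $\rho_i(f)(Df)^k\in\mathcal{U}$ for every solution with $\Sigma(f)\subset S$. Let $\mathcal{L}$ be the monic linear differential operator of order $n_0$ over $K$, given by a Wronskian, whose kernel is $\mathcal{U}$. Then these solutions satisfy
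\begin{equation}\label{wr}
\mathcal{L}\bigl(\rho_0(f)(Df)^k\bigr)=\mathcal{L}\bigl(\rho_1(f)(Df)^k\bigr)=0 .
\end{equation}

The next lemma is a form of the usual rigidity of maps to a hyperbolic curve.

\begin{lemma}\label{rigid}
Let $f$ be an element of a differential field extension of $(K,D)$. If $Df\neq0$ and $f$ satisfies (\ref{wr}), then $f$ is algebraic over $K$.
\end{lemma}

\begin{proof}
The field of constants of the extension is linearly disjoint from $K$ over $\C$, and over it the kernel of $\mathcal{L}$ is spanned by $\mathcal{U}$. So there is a finitely generated field of constants $\Omega_0$ such that both $\rho_i(f)(Df)^k$ lie in $\mathcal{U}\otimes\Omega_0$. Let $\Omega$ be an algebraic closure of $\Omega_0$. The ratio $f$ of these two elements is a non-constant rational function on the curve $B_{\Omega}$, and the differentials $\rho_i(f)(df)^k$ are regular on $B_\Omega$ outside $S$.

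Suppose that $f$ is transcendental over $K$. Then some derivation $\partial$ of $\Omega$ over $\C$, extended to the function field of $B_\Omega$ by $\partial K=0$, satisfies $\partial f\neq0$. This derivation preserves every local ring of $B_\Omega$, so it lowers the order at any point by at most one. At a point of $S$ it does not lower the order, since such a point has a local parameter in $K$.

We claim that $\varphi_i=\rho_i(f)(\partial f)^k$ is regular at every point $v$ of $B_\Omega$. This is clear if $f(v)$ is finite and is not a pole of $\rho_i$. Otherwise $f(v)\in\PP^1(\C)$. Let $u_1\in\C(u)$ be a local parameter at $f(v)$, and write $\rho_i(u)(du)^k=\rho(u)(du_1)^k$. Then $\rho$ has a pole of order at most $k$ at $f(v)$. With $f_1=u_1(f)$, we have $\varphi_i=\rho(f)(\partial f_1)^k$.

If $v\in S$, then $\ord_v\partial f_1\geq\ord_vf_1$, and so $\ord_v\varphi_i\geq0$. If $v\notin S$, then $\ord_v\partial f_1\geq\ord_vf_1-1=\ord_vdf_1$, and so
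$$
\ord_v\varphi_i\geq\ord_v\bigl(\rho_i(f)(df)^k\bigr)\geq0 .
$$
This proves the claim. Hence $\varphi_0$ and $\varphi_1$ are non-zero constants, and so is $f=\varphi_1/\varphi_0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
For each solution $f$ to be counted, choose a non-zero iterated partial derivative $P^{*}$ of $P$, possibly $P$ itself, which vanishes at $(f,\ldots,D^nf)$ and has least total degree with this property. There are at most $(q+1)^{n+1}$ choices, so we may fix $P^{*}$. Let $X_\nu$ be the last variable which occurs in $P^{*}$. If $\nu=0$ there are at most $q$ solutions, so assume that $\nu\geq1$.

Let $\mathfrak{Y}\subset\mathbb{A}^{\nu+1}(\overline{K})$ be the set of points $(f,Df,\ldots,D^{\nu}f)$ coming from the solutions that belong to $P^{*}$. By minimality, $H=\partial P^{*}/\partial X_\nu$ vanishes at no point of $\mathfrak{Y}$. Extend $D$ to $\overline{K}$, and let $\delta_0$ be the derivation of $\overline{K}[X_0,\ldots,X_\nu]$ which extends $D$ and has $\delta_0X_i=X_{i+1}$ for $i<\nu$ and $\delta_0X_\nu=0$. Put
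$$
\delta=H\delta_0-(\delta_0P^{*})\frac{\partial}{\partial X_\nu}.
$$
This derivation raises total degrees by at most $q$. Differentiating the equation $P^{*}=0$ shows that, for every polynomial $\varphi$ and every $\mathbf{p}\in\mathfrak{Y}$,
\begin{equation}\label{flow}
(\delta\varphi)(\mathbf{p})=H(\mathbf{p})\,D\bigl(\varphi(\mathbf{p})\bigr).
\end{equation}

Compute $\mathcal{L}(\rho_i(X_0)X_1^k)$ with $H^{-1}\delta$ in place of $D$. Clear the denominators, which are powers, with exponents $O(n_0+1)$, of $H$ and of $X_0\prod(X_0-\tau_l)$. We obtain polynomials $\Psi_0$ and $\Psi_1$, which vanish on $\mathfrak{Y}$ by (\ref{wr}) and (\ref{flow}). Their degrees, and also $q$, are at most
$$
\Theta=C_3(s+g+1),
$$
where $C_3\geq1$ depends only on $F$ and $q$.

\smallskip
\emph{Claim.} Let $W\subset\mathbb{A}^{\nu+1}_{\overline{K}}$ be an irreducible variety of positive dimension which meets $\mathfrak{Y}$. Then some polynomial of degree at most $\deg W+\Theta$ vanishes on $W\cap\mathfrak{Y}$ but not on $W$.
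\smallskip

Choose a transcendence basis of $\overline{K}(W)$ among the coordinates. For each remaining coordinate $X_j$, let $\varphi_j$ be the irreducible polynomial relation on $W$ between $X_j$ and this basis. It defines a linear projection of $W$, so $\deg\varphi_j\leq\deg W$. Since $\partial\varphi_j/\partial X_j$ does not vanish on $W$, the $\varphi_j$ generate the ideal of $W$ in the local ring of $\mathbb{A}^{\nu+1}$ at the generic point of $W$. By (\ref{flow}), each $\delta\varphi_j$ vanishes on $W\cap\mathfrak{Y}$. If one of them does not vanish on $W$, the claim holds.

Otherwise $\delta$ preserves the ideal of $W$. Since $W$ meets $\mathfrak{Y}$, neither $H$ nor $X_1$ vanishes on $W$. So $H^{-1}\delta$ makes $\overline{K}(W)$ a differential extension of $K$, in which $X_i$ is the $i$-th derivative of $X_0$, and $X_1\neq0$. If $\Psi_0$ and $\Psi_1$ both vanished on $W$, then Lemma \ref{rigid} would show that $X_0$ is algebraic over $K$ in this field. The same would hold for its derivatives, and $W$ would be a point. So one of $\Psi_0$, $\Psi_1$ has the required property, and the claim is proved.

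We now cover $\mathfrak{Y}$ by irreducible varieties, starting with $\mathbb{A}^{\nu+1}$. At each step we discard the varieties which do not meet $\mathfrak{Y}$. Each remaining variety of positive dimension is replaced by the components of its intersection with the hypersurface given by the claim. Let $d_i$ be the sum of the degrees after $i$ steps. B\'ezout's inequality gives
$$
d_0=1,\qquad d_{i+1}\leq d_i(d_i+\Theta),
$$
and so $2d_i\leq(4\Theta)^{2^{i-1}}$ for $i\geq1$, by induction. After $\nu+1$ steps only points remain. Hence $|\mathfrak{Y}|\leq(4\Theta)^{2^{n}}$, and the proposition follows.
\end{proof}

It remains to prove the last assertion of Theorem \ref{main}, when $g=0$ and $s$ is bounded. After its denominator is cleared, the first equation in (\ref{wr}) is a non-zero differential polynomial in $f$, because $\mathcal{L}$ is monic. Its order and degree are bounded in terms of $F$ and $s$. So Proposition \ref{count} bounds the number of solutions independently of $S$. Since $s\geq2$, it is enough to increase $C$. This completes the proof of Theorem \ref{main}.

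\section{Elliptic Curves and Unit Equations}\label{App}

\begin{proof}[Proof of Theorem \ref{ell}]
Take $F=x^3-27y^2$, with $(a,b,c)=(2,3,6)$. Consider a semistable elliptic curve
$$
Y^2=4X^3-xX-y
$$
over $K$ with at least one place of bad reduction. Its $j$-invariant is not constant, and $j=1728f/(f-27)$ with $f=x^3/y^2$. A change of Weierstrass equation replaces $(x,y)$ by an equivalent pair $(u^4x,u^6y)$. As the reduction at each point $v$ is good or multiplicative, a minimal equation at $v$ gives a pair which is primitive at $v$. So $f$ is a solution, and $\Sigma(f)$ is the set of places of bad reduction. Theorem \ref{main}, with $h=1$, bounds the number of $j$-invariants.

Two such curves with the same $j$-invariant are quadratic twists of each other. The twist is unramified everywhere, since a twist ramified at $v$ turns semistable reduction at $v$ into additive reduction. There are $4^g$ unramified twists. This proves (i) and (ii).

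For the last assertion, fix $h\geq2$. The curves with at least $s/h$ bad places number at most $s^{C(F,h)}$. By (i), the others number at most
$$
s^{C}\sum_{i\leq s/h}\binom{s}{i}\leq s^{C}(eh)^{s/h}.
$$
Here we have used that, by Lemma \ref{height}, each curve has at least three bad places. Since $h$ is arbitrary, the total is $\exp(o(s))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unit}]
Take $F=xy(x-y)$, with $(a,b,c)=(1,1,3)$. Every non-constant $f\in K$ is a solution, with $\Sigma(f)=f^{-1}\{0,1,\infty\}$ and $\sum m_v(f)=3\deg f$. The functions $f$ and $1-f$ are $S$-units exactly when $\Sigma(f)\subset S$. If $\deg f\geq s/h$ and $s\geq4hg$, then Lemma \ref{height} gives
$$
|\Sigma(f)|\geq\deg f-2g+2\geq\frac{s}{2h}.
$$
So the first assertion follows from Theorem \ref{main}, with $2h$ in place of $h$.

For the second assertion, let $S\subset\PP^1$ consist of $\infty$ and the roots of $Q$. The triple is determined up to scaling by $f=A_1/A_3$. The support of $f$ lies in $S$ and contains the $n$ roots of $Q$. So Theorem \ref{main} applies with $g=0$, $s=n+1$ and $h=2$.
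\end{proof}

\end{document}
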